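# The Potts model on maps of arbitrary genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $q$-state Potts model on random maps obeys the Eynard–Orantin topological recursion, for every complex $q$ and every rational system of vertex or face weights. This answers a question of Borot and Eynard. We deduce that its generating functions are differentially algebraic in every genus, and algebraic in every genus when an explicit reflection group is finite. This extends the planar theorems of Tutte and of Bernardi and Bousquet-Mélou to all genera. The groups $H_3$ and $H_4$ give algebraic cases that are new even on the sphere.

## 1. Introduction

### The generating functions

A map is a connected graph cellularly embedded in a closed oriented surface. It is rooted by marking a corner. Let $\mathfrak m$ be a map with edge set $E$, and let $B\subset E$. Write $c(B)$ for the number of components of the spanning subgraph $B$. Write $c^*(B)$ for the number of components of the spanning subgraph of the dual map formed by the duals of $E\setminus B$. Put
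$$Z_{\mathfrak m}=\sum_{B\subset E}s^{|B|}t^{|E\setminus B|}q^{c(B)}r^{c^*(B)},\qquad s=s_0\tau,\quad t=t_0\tau,\quad Q=qr .$$
The variable $\tau$ counts edges. The parameters $q,r\in\mathbb C$ and $s_0,t_0,u\in\mathbb C^*$ are fixed. By the Fortuin–Kasteleyn expansion:

- For $r=t_0=1$ and $s_0=\nu-1$, the weight $Z_{\mathfrak m}$ counts $q$-colourings of the vertices of $\mathfrak m$, with weight $\nu$ per monochromatic edge.
- For $q=s_0=1$ and $t_0=\nu-1$, it counts $r$-colourings of the dual map in the same way.

In positive genus these two models are not equivalent, which is why we keep both $q$ and $r$.

Let $P'(m)=\sum_{k\ge1}v_km^{k-1}$ be a rational function. Summing over rooted maps of genus $g$, define
$$T_g(m)=\sum_{\mathfrak m}\frac{Z_{\mathfrak m}}q\,u^{\#\text{faces}}\,m^{-1-\deg(\text{root vertex})}\prod_{\text{other vertices}}v_{\deg},\qquad G_g=\sum_kv_k[m^{-k-1}]T_g .$$

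Let $D$ be the degree of the rational map $m\mapsto m-sP'(m)$ for small $s\ne0$. We assume $D\ge2$.

- If the maximal allowed degree is $d$, then $D=d-1$. Thus $D=2$ for cubic maps and triangulations.
- For unrestricted maps, $P'=v/(1-m)$ and $D=2$.
- For maps with all degrees even, $P'=vm/(1-m^2)$ and $D=3$.

### Previous results

**Genus zero.** Tutte found a differential equation for properly coloured triangulations [Tu]. Bernardi and Bousquet-Mélou treated the Potts model on planar triangulations and on unrestricted planar maps. They proved algebraicity for $Q=2+2\cos(j\pi/k)\ne0,4$ [BB1], and differential algebraicity for all $Q$ [BB2]. The three-state series of triangulations was computed in [BN].

For larger degrees, differential algebraicity is known in special cases, such as spanning forests [BCo] and properly 3-coloured quadrangulations [BEP]. Planar solutions by matrix or loop models appear in [Ka, EB, BBG, ANW].

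**Higher genus.** One and two colours are well understood [EO, CEO, BCL]. Topological recursion holds for loop models with two-body interactions [BE1, BEO]. The Potts model on unrestricted maps is such a model [BBG], but we know of no all-genus reduction of this kind for prescribed degrees. For general multi-trace interactions one has only the *blobbed* recursion, which has extra terms in each topology [Bo, BGM].

Borot and Eynard asked whether "a topological recursion could solve the $q$-Potts matrix model for all topologies" [BE1, §7]. The question was raised again in [ANW, §6].

### New results

**Theorem A.** For all parameters and all small $\tau\neq0$, the correlators $\omega_{g,n}$ of §2 satisfy the Eynard–Orantin recursion (13), with no extra terms. Each $T_g$ with $g\ge 1$ is obtained from them by the finite formula (5).

For $r=1$, the $\omega_{g,n}$ include the Potts generating functions of genus $g$ with $n$ free boundaries.

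**Theorem B.** For all parameters and all $g\ge0$, the series $G_g$ and $[m^{-k-1}]T_g$ satisfy nontrivial polynomial differential equations in $\tau$.

**Theorem C.** For every $g\geq 0$, the series $T_g$ is algebraic over $\mathbb C(\tau,m)$ and $G_g$ is algebraic over $\mathbb C(\tau)$ in the following cases:

1. $Q\in\{1,2\}$ and $D$ is arbitrary;
2. $D=2$ and $Q=2+2\cos(j\pi/k)\ne0,4$, with $j,k$ integers;
3. $D\in\{3,4\}$ and $Q=(3\pm\sqrt5)/2$.

In every other case with $Q\notin\{0,\,2D/(D-1)\}$, the series $T_0$ is transcendental over $\mathbb C(\tau,m)$.

For example, Tutte's chromatic sums of triangulations are differentially algebraic on every orientable surface. The three-state Potts series of triangulations, cubic maps and unrestricted maps are algebraic in every genus.

To our knowledge, Theorem B for $D\ge3$ and general $Q$, case 3, and the converse in Theorem C are new even for $g=0$. We do not decide algebraicity at the two excluded values of $Q$.

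### Method

The main idea comes from Hock, Lindner and Wulkenhaar [HLW, §§3–5]. They realise an external-field matrix integral in Fock space and show that a linear symplectic shift acts as an $x$–$y$ duality. They use such dualities to obtain loop equations for systems with a nonstandard $\omega_{0,2}$. The dualities themselves are developed in [ABDKS, BDKS].

We apply a duality of this kind to each colour separately, and we prove the version we need. A rigidity lemma then excludes extra terms in the recursion. The auxiliary matrix $X$ below is Kazakov's [Ka]. Reflection groups are used to detect algebraic spectral curves in [BE2].

## 2. The matrix model

After rescaling $m$, assume that $P'$ has no pole in $|m|\le5$. Throughout, $|\tau|$ is sufficiently small, independently of $g$ and $n$.

### Trace cumulants

First let $q,r,N$ be positive integers, and put $u=\hbar N$. Take independent GUE matrices $X_1,\dots,X_r$ of size $N$ and variance $t\hbar$, and $G^{(1)},\dots,G^{(q)}$ of size $rN$ and variance $s\hbar$. Set $X=\bigoplus_aX_a$ and $M_i=X+G^{(i)}$. Insert the formal weight $\exp(\hbar^{-1}\sum_i\operatorname{Tr}P(M_i))$.

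A *trace cumulant* is a joint cumulant of resolvents $\operatorname{Tr}(m-M_i)^{-1}$ and $\operatorname{Tr}(x-X_a)^{-1}$. By Wick's theorem, an $n$-point trace cumulant equals $\sum_g\hbar^{2g-2+n}$ times a sum over maps of genus $g$ with $n$ marked vertices. A $G$-edge forces equal labels $i$ at its two ends. An $X$-edge forces equal labels $a$ on its two sides. In particular, the genus $g$ part of $\mathbb E\operatorname{Tr}(m-M_i)^{-1}$ is $T_g(m)$.

There are $O_g(13^k)$ rooted maps of genus $g$ with $k$ edges [BC]. So all fixed-genus trace cumulants are holomorphic for small $\tau$ and $|m|,|x|>1/2$, including infinity. Apart from the planar one-point functions, they vanish to order two at infinity in each variable.

### Complex $q$ and $r$

All coefficients are polynomials in $q,r,u$. They depend on the labels only through which labels coincide. We therefore allow all positive integers as labels. For a family $f_i$ that is eventually equal to $f_\infty$, we define
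$$\sum\nolimits_if_i:=qf_\infty+\sum_{i\ge1}(f_i-f_\infty).$$
We define $\sum_a$ in the same way, with $r$ in place of $q$.

For positive integer $q$, this is the ordinary sum over $1\le i\le q$, provided the other labels present are at most $q$. The formal identities below, including interchange of label sums, are derived for large integers $q,r$. They hold for complex $q,r$ by polynomiality.

### Fock space

Let $p_k$ stand for the trace of the $k$-th power of a matrix, with $p_0=rN$. On functions of $p_1,p_2,\dots$ define
$$W(x)=\sum_{k\ge0}p_kx^{-k-1},\qquad \phi(x)=\sum_{k\ge1}kx^{k-1}\partial_{p_k},\qquad J=W+\phi .$$
Then $[\phi(x),W(x')]=(x-x')^{-2}$, expanded in $|x|<|x'|$. Normal ordering puts $\phi$ on the right.

By the chain rule, the matrix Laplacian acts as
$$L=\operatorname{Res}_{x=0}(W\phi^2+W^2\phi)\,dx=\tfrac13\operatorname{Res}_{x=0}{:}J^3{:}\,dx .$$
Thus $H=e^{s\hbar L/2}$ is the operator of averaging over $G^{(i)}$. Put $\Psi_0=\exp(\hbar^{-1}\sum_kv_kp_k/k)$ and $\Psi=H\Psi_0$. With sources $h_a(x)=\sum_{k\ge0}h_{a,k}x^k$ and $\mu_i=(\mu_{i,k})_{k\ge1}$, set
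$$\mathcal Z=\mathbb E_X\Big[e^{\sum_a\operatorname{Tr}h_a(X_a)}\prod_i\Psi\big(p(X)+\mu_i\big)\Big].$$

Introduce the commuting operators
$$W_a(x)=\sum_kx^{-k-1}\partial_{h_{a,k}},\qquad \phi_i(x)=\sum_kkx^{k-1}\partial_{\mu_{i,k}},\qquad J_i=\phi_i+\sum\nolimits_aW_a .$$
For a list $K$ of these operators, let $\langle K\rangle=K\log\mathcal Z|_{h=\mu=0}$. Each coefficient in $\tau$ of this bracket is a Laurent series with finite polar part in the variables $x$.

We show in §3 that $\langle K\rangle=\sum_g\hbar^{2g-2+|K|}\langle K\rangle_g$. For fields $\psi_k$ chosen among the $W_a$ and $J_i$, define
$$\Omega_{g,n}=\langle\psi_1(x_1)\cdots\psi_n(x_n)\rangle_g+\frac{\delta_{g,0}\,\delta_{n,2}\,\delta_{\psi_1,\psi_2}}{(x_1-x_2)^2},\qquad \omega_{g,n}=\Omega_{g,n}\,dx_1\cdots dx_n .$$
Each field will live on its own component of the spectral curve.

## 3. The duality

Define the power series in $w$
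$$\mathcal E(x,w)=\frac1{\hbar w}\Big({:}\exp\int_{x-\hbar w/2}^{x+\hbar w/2}J\,{:}-1\Big)=J(x)+\frac{\hbar w}2\,{:}J(x)^2{:}+O(w^2).$$

**Lemma 1.** $\mathcal E\,H=H\,\big(e^{s\partial_x\partial_w}\mathcal E\big)$.

*Proof.* Let $\Gamma=(x-x')^{-1}{:}\exp\int_{x'}^xJ{:}$. Wick's theorem gives
$$[\Gamma,L]=\tfrac13\big(\operatorname{Res}_{z=x}+\operatorname{Res}_{z=x'}\big)\,{:}\Big(J(z)+\frac1{z-x}-\frac1{z-x'}\Big)^3\Gamma{:}\,dz .$$
Put $R(z)=J(z)-1/(z-x')$. The contribution of $z=x$ is ${:}(R(x)^2+R'(x))\Gamma{:}=\partial_x^2\Gamma$. Similarly, the contribution of $z=x'$ is $-\partial_{x'}^2\Gamma$.

In centre and difference coordinates this reads $[\mathcal E,L]=2\hbar^{-1}\partial_x\partial_w\mathcal E$. Exponentiating gives the claim. ∎

Set
$$y(m)=P'(m)+T_0(m),\qquad x(m)=m-sy(m).$$
On the annulus $1\le|x|\le4$, the function $x(m)$ has an inverse $m(x)=x+O(\tau)$. Lagrange's formula states that $\sum_k\frac{s^k}{k!}\partial_x^k(y^kf)=f(m(x))\,m'(x)$. Together with $e^{s\partial_x\partial_w}w=(w+s\partial_x)e^{s\partial_x\partial_w}$, it gives
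$$e^{s\partial_x\partial_w}\big[w^je^{wy(x)}A(x)\big]=(w+s\partial_x)^j\big[e^{wy(m(x))}A(m(x))\,m'(x)\big].\tag{1}$$

Take $n\geq 1$ operators $\mathcal E(x_k,w_k)$ with labels $i_k$, and a list $K$ of $X$-resolvents. Order the operators with label $i$ by increasing $k$. We can apply them to $\Psi$ and evaluate at $X$, or apply them to $\Psi_0$ and evaluate at $M_i$. Call the resulting joint cumulants $c^X$ and $c^M$. By Lemma 1,
$$c^X=\prod_ke^{s\partial_{x_k}\partial_{w_k}}\,c^M .$$
Ordered and normally ordered cumulants of the $J$'s differ only by $\delta_{i_1i_2}(x_1-x_2)^{-2}$ in the two-point function. So $c^X$ at $w=0$ generates the functions $\Omega$.

We now compute $c^M$, writing $m_k$ for its arguments. Use Wick's theorem, the relation $\phi\Psi_0=\hbar^{-1}P'\Psi_0$, and
$$\int_{m-\hbar w/2}^{m+\hbar w/2}f=\sum_{l\geq0}\frac{(\hbar w)^{2l+1}f^{(2l)}(m)}{4^l(2l+1)!}.$$
Apart from the subtracted constant in the one-point function, $c^M$ equals $\prod_ke^{w_ky(m_k)}/(\hbar w_k)$ times a sum of connected products of two kinds of factors:

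- **(a)** $w_k^{2l+1}y^{(2l)}(m_k)$, with $l\ge1$.
- **(b)** A fixed-genus trace cumulant other than $T_0$, or a contraction $\delta_{i_ki_{k'}}(m_k-m_{k'})^{-2}$ with $k\ne k'$. Each $M$-argument is acted on by some $w^{2l+1}\partial^{2l}$ and is attached to one of the pairs $(m_k,w_k)$.

Consider the incidence graph between the $n$ operators and the factors (b). A term has order $\hbar^{2g-2+n+|K|}$, where $g$ is the first Betti number of this graph, plus the genera of all factors, plus all the indices $l$. So only finitely many terms contribute in each genus.

Except for the planar one-point function, every $k$ occurs in some factor. The genus $g$ part of $c^M$ is therefore $e^{\sum w_ky(m_k)}\sum_{\mathbf j}A_{g,\mathbf j}(\mathbf m)\mathbf w^{\mathbf j}$, a finite sum over $\mathbf j\ge0$. By (1),
$$c^X_g=\sum_{\mathbf j}\prod_k(w_k+s\partial_{x_k})^{j_k}\Big[e^{\sum w_ky(m_k)}A_{g,\mathbf j}(\mathbf m)\prod_k\frac{dm_k}{dx_k}\Big]_{m_k=m(x_k)}.\tag{2}$$
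For the planar one-point function, Lagrange's formula applied to $(e^{wy}-1)/w$ gives
$$\langle J_i(x)\rangle_0=y(m(x))=(m(x)-x)/s.\tag{3}$$

This proves the genus expansion of all brackets and their convergence on the annulus. For the fields $J_i,J_j$, formula (2) reads
$$\omega_{0,2}=\Big(\frac{\delta_{ij}}{(m_1-m_2)^2}+\text{a trace cumulant}\Big)dm_1\,dm_2 .\tag{4}$$

**The inverse formula.** For a single operator and empty $K$, we have
$$c^X=\frac1{\hbar w}\Big(\exp\sum_{n\geq1}\frac1{n!}\int\!\cdots\!\int\langle J_1\cdots J_1\rangle-1\Big),$$
where each integral runs from $x-\hbar w/2$ to $x+\hbar w/2$. For $g\ge1$, its genus $g$ part is a finite sum $e^{w\langle J_1\rangle_0}\sum_j\tilde A_{g,j}(x)w^j$. Each $\tilde A_{g,j}$ is a polynomial over $\mathbb Q$ in partial derivatives of the brackets $\langle J_1\cdots J_1\rangle_{g'}$, evaluated at $(x,\dots,x)$. Applying (1) with $-s$ in place of $s$, and setting $w=0$, gives
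$$T_g(m)=\sum_j(-s\partial_m)^j\big[\tilde A_{g,j}(x(m))\,x'(m)\big].\tag{5}$$

### Analytic consequences

Let $S$ be the exterior of the curve $m(\{|x|=1\})$ in the $m$-sphere. The field $J_i$ lives on a copy $S_i$ of $S$.

The critical points of $x$ on $S$ solve $y'(m)=1/s$, so they lie near the poles of $P'$. Rouché's theorem locates them.

- Near a finite pole $m_0$ of order $k$ there are $k+1$ of them. They satisfy $(m-m_0)^{k+1}\sim\text{const}\cdot s$ and $x-m_0\sim(1+1/k)(m-m_0)$.
- If $P'$ has a pole of order $k\ge2$ at infinity, there are $k-1$ more. They satisfy $m^{k-1}\sim\text{const}/s$ and $x\sim(1-1/k)m$.

Hence the critical points are simple, and their critical values are distinct and lie outside $|x|\le4$.

Near a simple branch point $\beta$, write $x=e_\beta+\zeta^2$ and let $z\mapsto\bar z$ be the involution $\zeta\mapsto-\zeta$. Put $\Delta_\beta f=f(z)-f(\bar z)$. We call $(g,n)$ *stable* if $2g-2+n>0$. For a list $K$ of $n$ further points, the *loop equations* at $\beta$ are the following statements.

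**(L)** $\Omega_{g,n+1}(z,K)+\Omega_{g,n+1}(\bar z,K)$ is holomorphic at $\beta$.

**(Q)** The following expression is holomorphic at $\beta$:
$$\Delta_\beta\Delta'_\beta\,\Omega_{g-1,n+2}(z,z',K)\big|_{z'=z}+\sum_{\substack{g_1+g_2=g\\K_1\sqcup K_2=K}}\Delta_\beta\Omega_{g_1,1+|K_1|}(z,K_1)\;\Delta_\beta\Omega_{g_2,1+|K_2|}(z,K_2).$$
Here $\Delta'$ acts on $z'$. When $(g,n)=(1,0)$, we subtract $2(x-x')^{-2}$ before setting $z'=z$.

**Lemma 2.** In each $J$-variable, a stable $\omega_{g,n}$ extends holomorphically to $S$ minus the critical points. The loop equations hold at the critical points.

*Proof.* Formula (2) gives a meromorphic continuation. Its only possible poles are at critical points, on diagonals, and at poles of $x$.

*Diagonals.* Each $\tau$-coefficient of (2) at $w=0$ is a rational function. In the stable case it equals a bracket, which is a Laurent series with finite polar part. So it has no pole at $x_k=x_{k'}$. Hence there is no diagonal pole on the annulus, and by continuation there is none on $S$.

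*Poles of $x$.* Let $x$ have a pole of order $k$ at some point of $S$. In the variable concerned, $\omega_{g,n}$ is a sum of terms $(s\,d\circ\frac1{dx})^j(A\,dm)$. The factors (a) in $A$ have total $w$-degree at most $j+1$.

At a finite pole, a factor (a) has pole order $k+2l\le k(2l+1)-(k-1)$, and the factors (b) are holomorphic. At infinity there are at most $j$ factors (a), each $O(m^{k-2})$, and the factors (b) are $O(m^{-2})$. At least one factor is present, so $A=O(m^{kj-2})$ there.

In both cases $A\,dm$ is holomorphic if $j=0$, and has a pole of order at most $kj+1$ if $j\geq1$. For $j\ge1$, the function to which the last $d$ is applied therefore has order at least
$$-(kj+1)+(k+1)+k(j-1)=0 .$$
Its differential is holomorphic.

*Loop equations.* If $f$ is holomorphic at a critical point, the sum of $f\,dm/dx$ over the two local sheets is holomorphic in $x$. So the sum of (2) over the two sheets in $m_1$ is holomorphic. Set $w_k=0$ for $k\ge2$. The coefficient of $w_1^0$ gives (L).

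The coefficient of $w_1^1$ shows that inserting ${:}J(z)^2{:}+{:}J(\bar z)^2{:}$ gives a holomorphic function. Now use
$$2J(z)^2+2J(\bar z)^2=(J(z)+J(\bar z))^2+(\Delta_\beta J)^2 .$$
The first square on the right contributes a holomorphic function by (L). When $(g,n)=(1,0)$ we also use that, by (4), the sum of $\Omega_{0,2}$ over both sheets in both variables is $2(x-x')^{-2}$ plus a holomorphic function. This gives (Q). The case $(g,n)=(0,0)$ is immediate from (3). ∎

## 4. The cut of $X$

Put $\Phi=\sum_i\phi_i$ and $V_a=2W_a+\Phi$. Integrate by parts in $X_a$ against $(x-X_a)^{-1}$. This shows that
$$\Big(W_a^2+W_a\Phi+\big(h_a'(x)-\tfrac{x}{t\hbar}\big)W_a\Big)\mathcal Z$$
contains no negative powers of $x$.

For a list $K$ of operators $W_b$ and $\phi_j$, define $Y^g_a(x;K)=\langle V_a(x)K\rangle_g$, with two corrections in genus zero:

- add $-x/t$ if $K$ is empty;
- add $\delta_{ab}(x-x')^{-2}$ if $K=(W_b(x'))$.

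Extend this definition multilinearly in $K$. Complete the square in the identity above, divide by $\mathcal Z$, and apply $K$. We find that
$$\langle V_a(x)V_a(x)K\rangle_{g-1}+\sum_{\substack{g_1+g_2=g\\K_1\sqcup K_2=K}}Y_a^{g_1}(x;K_1)\,Y_a^{g_2}(x;K_2)\tag{6}$$
has no negative powers of $x$.

We take the arguments of $K$ in $3<|x'|<4$. Then (6) extends holomorphically to the disc $\mathbb D=\{|x|<3\}$.

**The planar term.** Let $Y=Y_a^0(x;\emptyset)$. On the annulus, $tY=-x+O(\tau)$. By (6), $Y^2$ is holomorphic in $\mathbb D$. By Rouché's theorem it has exactly two zeros $e_\pm$ there, and they tend to $0$ with $\tau$.

These zeros are distinct. Otherwise $Y$, and hence $\langle W_a\rangle_0$, would be holomorphic in $\mathbb D$. Then $\langle W_a\rangle_0$ would be entire, contradicting $\langle W_a\rangle_0\sim u/x$ at infinity.

Put $\sigma=(x-e_+)(x-e_-)$ and $\ell=[e_-,e_+]$. Then $Y/\sqrt\sigma$ is holomorphic and nowhere zero in $\mathbb D$. Call a function on the annulus *odd* if it equals $\sigma^{-d-1/2}$ times a holomorphic function on $\mathbb D$, for some integer $d$.

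**Lemma 3.** Every $Y^g_a(x;K)$ is odd. When $g=0$ and $|K|=1$, one can take $d=0$. Moreover,
$$\langle V_a(x)V_b(x')\rangle_0+\frac{2\delta_{ab}}{(x-x')^2}=\frac{\chi_{ab}(x,x')}{(x-x')^{2\delta_{ab}}\sqrt{\sigma(x)}\sqrt{\sigma(x')}},\tag{7}$$
where $\chi_{ab}$ is holomorphic on $\mathbb D^2$, the function $\chi_{aa}$ is symmetric, and $\chi_{aa}(x,x)=2\sigma(x)$.

*Proof.* For $g=0$ and $|K|=1$, expression (6) is $2Y\cdot Y_a^0(x;K)$. This gives the second claim.

A holomorphic function on a product of annuli, with no negative powers in any variable, extends to the polydisc. Apply this to the function $\chi_{ab}$ defined by (7), using the second claim and symmetry. The value of $\chi_{aa}$ on the diagonal follows because the bracket is regular there.

Now use induction on $2g+|K|$. In (6), every term other than $2Y\cdot Y_a^g(x;K)$ is meromorphic in $\mathbb D$ with poles only at $e_\pm$. For the products, this is the induction hypothesis. For the first term, it follows from oddness in both variables, or from (7) when $(g,K)=(1,\emptyset)$. Dividing by $Y$ finishes the proof. ∎

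Let $C_a$ be the part of the Riemann surface of $\sqrt\sigma$ consisting of the first sheet and both sheets over $\mathbb D$. We have $2W_a=V_a-\Phi$, and $\Phi$ produces no negative powers. So the correlators continue to $C_a$ in each $W_a$-variable, and the continuation is joint by the polydisc argument above.

At a branch point $\beta$ of $C_a$ we get $\Delta_\beta\Omega_{g,n+1}(z,K)=Y_a^g(x;K)$. Hence (L) holds at $\beta$, and (Q) is the holomorphy of (6). As at the critical points, the sum of $\Omega_{0,2}$ over both sheets in both variables is $2(x-x')^{-2}$ plus a holomorphic function, namely $\langle\Phi(x)\Phi(x')\rangle_0$.

The **spectral curve** is
$$\Sigma=\bigsqcup_aC_a\;\sqcup\;\bigsqcup_iS_i,$$
equipped with $x$, $\omega_{0,1}$ and $\omega_{0,2}$. Its branch points are the points $e_\pm\in C_a$ and the critical points on the $S_i$. Sums over branch points follow the label convention of §2.

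At every branch point, $\Delta_\beta\Omega_{0,1}$ has a simple zero in $\zeta$. This follows from (3) and the description of $Y$. Also, (4) and Lemma 3 give
$$\Delta_\beta\Delta'_{\beta'}\Omega_{0,2}=\delta_{\beta\beta'}\frac{\zeta^2+\zeta'^2}{\zeta\zeta'(\zeta^2-\zeta'^2)^2}+\frac{\kappa_{\beta\beta'}(\zeta^2,\zeta'^2)}{\zeta\zeta'}\tag{8}$$
with $\kappa_{\beta\beta'}$ holomorphic. To deduce this from (7), note that a symmetric holomorphic function vanishing at $x=x'$ is divisible by $(x-x')^2$.

## 5. Proof of Theorem A

A **tuple** $f$ consists of a constant $\lambda$ and eventually constant families $(f_a)$, $(f_i)$ with the following properties.

- **(T1)** $f_a$ is holomorphic on $\mathbb C\setminus\ell$ and vanishes at infinity.
- **(T2)** $f_i$ is meromorphic on $S$, with poles only at critical points and at poles of $x$. At each critical point, $f_i(z)+f_i(\bar z)$ is holomorphic.
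- **(T3)** Put $F=\sum_af_a$. Each $\varphi_i=f_i-F$ extends holomorphically from the annulus to $\mathbb D$, and each $Y_a(f)=2f_a+\sum_i\varphi_i+\lambda x$ is odd.

A tuple is thus a function on $\Sigma$. Write $\Delta_\beta f=\sum_{j\text{ odd}}f_{\beta,j}\zeta^j$. The coefficients $f_{\beta,j}$ with $j\le-3$ are its *principal parts*.

The *data at infinity* of $f$ are $\lambda$ and the polar parts of $f\,dx$ at the poles of $x$. At a pole of order $k$ we use the coordinate $x^{-1/k}$. A tuple is **admissible** if its data at infinity vanish. The operators $\partial_x$ and $\partial_x\circ x$ preserve admissibility.

By Lemmas 2 and 3, $\eta_0:=\Omega_{0,1}$ is a tuple with $\lambda=-1/t$ and no principal parts. By the same lemmas, each stable $\Omega_{g,n+1}(\cdot,K)$ is admissible.

**Lemma 4 (rigidity).** An admissible tuple with no principal parts is zero.

*Proof.* Let $\|\cdot\|$ be the supremum norm on $|x|=2$. The constants $C$ below do not depend on $\tau$.

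By hypothesis $f_i\,dx=j(m)\,dm$, where $j$ is holomorphic on $S$ and $j=O(m^{-2})$. For $|x|=2$, Cauchy's formula gives
$$\varphi_i(x)=\frac1{2\pi\mathrm i}\oint_{|m|=5/2}j(m)\Big(\frac1{x(m)-x}-\frac1{m-x}\Big)dm,$$
since the subtracted term integrates to zero. The kernel is $O(\tau)$. For $|m|=5/2$ we also have
$$j(m)=\frac1{2\pi\mathrm i}\oint_{|x|=2}\frac{(F+\varphi_i)(x)\,dx}{m-m(x)} .$$
Hence $\|\varphi_i\|\le C|\tau|(\|F\|+\|\varphi_i\|)$. For small $\tau$ this gives $\|\varphi_i\|\le C|\tau|\,\|F\|$.

Next, $\sqrt\sigma\,Y_a(f)$ is holomorphic in $\mathbb D$, while $\sqrt\sigma f_a$ has only negative powers of $x$. So $2\sqrt\sigma f_a$ is the negative part of the Laurent series of $-\sqrt\sigma\sum_i\varphi_i$. Cauchy's formula on $|x|=3/2$ gives $\|f_a\|\le C\|\sum_i\varphi_i\|$.

Both arguments are linear, so they also apply to the sums over labels. They give
$$\Big\|\sum\nolimits_i\varphi_i\Big\|\le C|q\tau|\,\|F\|,\qquad \|F\|\le C|r|\,\Big\|\sum\nolimits_i\varphi_i\Big\| .$$
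For small $\tau$, both sums therefore vanish. The individual estimates then give $f=0$. ∎

Define functions $\xi_{\beta,k}$ on $\Sigma$ by expanding at $z'=\beta$:
$$\Delta'_\beta\Omega_{0,2}(z,z')=\sum_{k\ge0}(2k+1)\,\zeta'^{\,2k-1}\,\xi_{\beta,k}(z).\tag{9}$$

**Lemma 5.** The function $\xi_{\beta,k}$ is an admissible tuple. Its only principal part is $\zeta^{-2k-3}$ at $\beta$.

*Proof.* Suppose first that $\beta\in S_j$. For $z'\in S_j$ in the annulus $3<|x'|<4$, the function $\Omega_{0,2}(\cdot,z')$ has
$$\varphi_i=\langle\phi_i(x)J_j(x')\rangle_0+\delta_{ij}(x-x')^{-2},\qquad Y_a=Y_a^0(x;J_j(x')).$$
So it satisfies (T1) and (T3). These conditions say that certain Laurent coefficients vanish. They therefore persist when $z'$ is continued outwards to $\beta$. Condition (T2) for $\xi_{\beta,k}$ follows from (4).

Suppose next that $\beta\in C_b$. For the left side of (9) we have $\varphi_i=\langle\phi_i(x)V_b(x')\rangle_0$, and $Y_a$ is the left side of (7). Expanding at $z'=\beta$ gives (T1) and (T3). On each $S_i$ the corresponding differential is holomorphic, because it is obtained from a mixed trace cumulant by Cauchy integrals in $x'$.

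In both cases the data at infinity vanish, because the differentials defined by two-point trace cumulants are holomorphic at the poles of $x$. Finally, the first term of (8) expands as $\delta_{\beta\beta'}\sum_k(2k+1)\zeta'^{\,2k-1}\zeta^{-2k-3}$. This gives the principal parts. ∎

By Lemmas 4 and 5, every admissible tuple satisfies
$$f=\sum_\beta\sum_{k\ge0}f_{\beta,-2k-3}\,\xi_{\beta,k}.\tag{10}$$

Let $\Theta_\beta$ be the expression in (Q), with the two terms containing $\Omega_{0,1}$ removed. Recall that $\Delta_\beta\eta_0$ has a simple zero. For stable $(g,n+1)$, equations (Q) and (10) therefore give
$$\Omega_{g,n+1}(z_0,K)=-\sum_{\beta,k}\xi_{\beta,k}(z_0)\,[\zeta^{-2k-3}]\,\frac{\Theta_\beta}{2\Delta_\beta\eta_0}.\tag{11}$$

Integrating (9) gives
$$\tfrac12\int_{\bar z}^z\omega_{0,2}(z_0,\cdot)=dx(z_0)\sum_k\xi_{\beta,k}(z_0)\,\zeta^{2k+1}.\tag{12}$$
Now use $4\psi(z)\psi(\bar z)=(\psi(z)+\psi(\bar z))^2-(\Delta_\beta\psi)^2$. By (L), and the description of the even part of $\Omega_{0,2}$ above, the square bracket in (13) below equals $(-\Theta_\beta/4+\text{holomorphic})\,dx^2$. The holomorphic term contributes no residue. So (11) becomes
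$$\omega_{g,n+1}(z_0,K)=\sum_\beta\operatorname*{Res}_{z=\beta}\frac{\frac12\int_{\bar z}^z\omega_{0,2}(z_0,\cdot)}{\omega_{0,1}(z)-\omega_{0,1}(\bar z)}\Big[\omega_{g-1,n+2}(z,\bar z,K)+{\sum}'\omega_{g_1,1+|K_1|}(z,K_1)\,\omega_{g_2,1+|K_2|}(\bar z,K_2)\Big].\tag{13}$$
Here $\sum'$ runs over $g_1+g_2=g$ and $K_1\sqcup K_2=K$, omitting the terms that contain $\omega_{0,1}$. The identity extends from the annulus to all $K$ by continuation. This is the Eynard–Orantin recursion, and Theorem A is proved. ∎

### The structure of $T_g$

Let $\Bbbk$ be the countable field generated over $\mathbb Q$ by $q,r,s_0,t_0,u$ and the $v_k$. Let $\mathcal R$ be the ring generated over $\Bbbk[\tau]$ by:

- the branch values $e_\beta$;
- all coefficients $(\eta_0)_{\beta,j}$ and $(\xi_{\beta',k})_{\beta,j}$;
- the inverses $1/(\eta_0)_{\beta,1}$.

**Lemma 6.** For $g\ge1$, the function $T_g(m(x))$ is a polynomial over $\mathcal R$ in $x$, in $1/m'(x)$, and in the $S_1$-components of $\eta_0$ and the $\xi_{\beta,k}$ together with their $x$-derivatives.

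*Proof.* By induction from (8), (9) and (11), each stable $\Omega_{g,n}$ is a finite $\mathcal R$-linear combination of products $\prod_l\xi_{\beta_l,k_l}(z_l)$. By (5), it remains to treat the derivatives of $\langle J_1J_1\rangle_0$ on the diagonal.

The operator $(x-x')\partial_x+2$ annihilates $(x-x')^{-2}$. So it sends $\Omega_{0,2}(\cdot,z')$, for $z'\in S_1$, to an admissible tuple. By (9) and (10),
$$\big((x-x')\partial_x+2\big)\langle J_1(x)J_1(x')\rangle_0=\tfrac12\sum_\beta(x'-e_\beta)\,\xi_{\beta,0}(z)\,\xi_{\beta,0}(z').$$
This operator multiplies the Taylor coefficient of $(x-x')^k$ by $k+2$. All derivatives on the diagonal therefore have the required form. ∎

## 6. Proof of Theorem B

Let $\tau$ range over a small disc not containing $0$, and let $\mathcal M$ be the field of meromorphic functions on that disc. The $e_\beta$, $\eta_0$ and $\xi_{\beta,k}$ depend holomorphically on $\tau$. A dot denotes $d/d\tau$, and $\partial_\tau$ is taken at fixed $x$.

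If $f$ is a holomorphic family of tuples, then $\partial_\tau f$ is a tuple. Its data at infinity are the derivatives of those of $f$, and
$$(\partial_\tau f)_{\beta,j}=\dot f_{\beta,j}-(j/2+1)\,\dot e_\beta\,f_{\beta,j+2}.\tag{14}$$

**Step 1. The data at infinity of $\eta_0$ are algebraic over $\Bbbk(\tau)$.**

We have $\lambda=-1/t$, and on $C_a$ the polar part is $u\,dx/x$. Near a pole of $x$ on $S$, let $\hat m(x)$ be the local inverse of $m\mapsto m-sP'(m)$. Then $m=\hat m(x+sT_0(m))$. By (3),
$$\eta_0\,dx=\frac{\hat m(x)-x}s\,dx+T_0(m)\,(1+o(1))\,d\hat m .$$
The last term is holomorphic at a finite pole. At $m=\infty$ it has at most a simple pole, with residue $-ru$. The Puiseux coefficients of $\hat m$ are algebraic over $\Bbbk(\tau)$, which proves the claim. Note also that $\eta_0=O(x)$ at all poles of $x$.

**Step 2. A finite family of tuples.**

Define
$$\eta_{l+1}=\partial_\tau\eta_l-\tfrac12\sum_\beta\dot e_\beta\,(\eta_l)_{\beta,-1}\,\xi_{\beta,0}.\tag{15}$$
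By (14), no $\eta_l$ has principal parts. The data at infinity of $\eta_l$ are the $l$-th derivatives of those of $\eta_0$.

By Step 1, these data all lie in one finite-dimensional vector space over $\mathbb C(\tau)$. By Lemma 4, the $\eta_l$ themselves span a finite-dimensional space over $\mathbb C(\tau)$.

**Step 3. Linear differential equations in $x$.**

Let $f$ be either $\xi_{\beta,0}$, where $\beta$ has label $1$, or $\partial_x^2\eta_l$. This tuple is admissible; in the second case this follows from $\eta_l=O(x)$. It is also invariant under the label permutations that fix $1$.

The tuples $\partial_x^\alpha(x^{\alpha'}f)$ with $0\le\alpha'\le\alpha\le k$ are admissible, since these operators are polynomials in $\partial_x$ and $\partial_x\circ x$. There are $(k+1)(k+2)/2$ such tuples. Their principal parts are described by only $O(k)$ elements of $\mathcal M$. For large $k$, Lemma 4 therefore gives a nontrivial linear relation among them.

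Thus every component of $\xi_{\beta,0}$ and of $\eta_l$ satisfies a nonzero linear differential equation over $\mathcal M[x]$. The same holds for their images under each $\Delta_{\beta'}$.

Such an equation gives a linear recurrence for the Puiseux coefficients at $e_{\beta'}$. The leading coefficient of the recurrence is a nonzero polynomial in the index. So all these Puiseux coefficients lie in a finitely generated extension of $\mathbb C$.

**Step 4. A differential field of finite transcendence degree.**

Let $\mathbb K\subset\mathcal M$ be generated over $\mathbb C(\tau)$ by the $e_\beta$ and all the coefficients $(\eta_l)_{\beta,j}$ and $(\xi_{\beta',k})_{\beta,j}$. By (10),
$$\partial_x\xi_{\beta,k}=-(k+\tfrac32)\,\xi_{\beta,k+1}-\tfrac12\sum_{\beta'}(\xi_{\beta,k})_{\beta',-1}\,\xi_{\beta',0},\tag{16}$$
$$\partial_\tau\xi_{\beta,k}=(k+\tfrac32)\,\dot e_\beta\,\xi_{\beta,k+1}+\tfrac12\sum_{\beta'}\dot e_{\beta'}\,(\xi_{\beta,k})_{\beta',-1}\,\xi_{\beta',0}.\tag{17}$$

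Up to relabelling there are finitely many branch points. So Steps 2 and 3, together with (16), show that $\mathbb K$ has finite transcendence degree over $\mathbb C$.

Since $\eta_1=\partial_\tau\eta_0$, equation (14) gives
$$\dot e_\beta=-2(\eta_1)_{\beta,-1}/(\eta_0)_{\beta,1}\in\mathbb K .$$
Equations (14), (15) and (17) then show that $\mathbb K$ is closed under $d/d\tau$.

Now adjoin to $\mathbb K$ the variable $x$, the $S_1$-components of all $\eta_l$ and $\xi_{\beta,k}$, and all their $x$-derivatives. Call the resulting field of functions of $(x,\tau)$ the field $\mathbb F$. By Steps 2 and 3 and equations (15)–(17), it has finite transcendence degree over $\mathbb C$ and is closed under $\partial_x$ and $\partial_\tau$.

The field $\mathbb F$ contains $m=x+s\eta_0$. It is therefore closed under $\partial_m$ and under $\partial_\tau$ at fixed $m$. It contains $T_0=\eta_0-P'(m)$, and it contains every other $T_g$ by Lemma 6.

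**Step 5. Conclusion.**

For each $j$, the successive $\tau$-derivatives of $(m^2\partial_m)^jT_g$ at fixed $m$ lie in $\mathbb F$. So they satisfy a nonzero polynomial relation with constant coefficients. By analytic continuation, this relation holds for all small $\tau$ and all $|m|>1/2$, including $m=\infty$.

Differentially algebraic series form a ring. It follows that every Taylor coefficient of $T_g$, at any such $m$, is differentially algebraic in $\tau$. Finally,
$$G_g=\frac1{2\pi\mathrm i}\oint_{|m|=1}mP'(m)\,T_g(m)\,dm.\tag{18}$$
Taking residues outside the circle expresses $G_g$ as a finite linear combination of these Taylor coefficients. ∎

## 7. Proof of Theorem C

### The monodromy group

Fix a small $\tau\ne0$. Glue $\mathbb D$ to $S$ along the annulus, using $x(m)$. This gives a compact connected surface $\hat S$ on which $x$ has degree $D$. Let $z_0(x),\dots,z_{D-1}(x)$ be the sheets over $\mathbb D$, where $z_0$ is the glued disc.

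The loops around the finite critical values act on the sheets by transpositions. They generate a transitive group, which is therefore the full symmetric group $\mathfrak S_D$.

For a tuple $f$, the function $f_i=F+\varphi_i$ extends to $\hat S\setminus\ell$. Put $U_j=r\sum_if_i(z_j(x))$, and define
$$\alpha_0=\sum\nolimits_aY_a(f)=(2-Q)F+U_0+r\lambda x,\qquad \alpha_j=U_j-U_{j-1}\quad(1\le j<D).$$

A loop that avoids $\ell$ fixes $F$ and permutes the $U_j$. A loop around $e_+$ or $e_-$ changes the sign of $\alpha_0$ and fixes the $\varphi_i$. It therefore acts by
$$F\mapsto F-\alpha_0,\qquad U_0\mapsto U_0-Q\alpha_0,$$
and fixes the other $U_j$.

Hence these functions continue along every path avoiding the branch values, with moderate growth at those values and at infinity. The monodromy of the $\alpha_j$ is given by the matrix group $\mathcal G$ generated by reflections $\varrho_0,\dots,\varrho_{D-1}$. These act by $\varrho_j\alpha_j=-\alpha_j$ and
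$$\varrho_0\alpha_1=\alpha_1+Q\alpha_0,\qquad \varrho_j\alpha_{j\pm1}=\alpha_{j\pm1}+\alpha_j\quad(j\ge1),$$
and they fix the remaining basis vectors. The Cartan determinant is $2D-(D-1)Q$.

**Lemma 7.** The group $\mathcal G$ is finite exactly in cases 1–3 of Theorem C.

*Proof.* On the span of $\alpha_0$ and $\alpha_1$, the matrix of $\varrho_0\varrho_1$ is nonscalar, with determinant $1$ and trace $Q-2$. It has finite order exactly when $Q$ is a Galois conjugate of $4\cos^2(\pi/k)$ for some $k\ge3$.

Galois conjugation preserves finiteness, so take $Q=4\cos^2(\pi/k)$. Replace $\alpha_0$ by $\sqrt Q\,\alpha_0$. We obtain the geometric representation of the rank $D$ Coxeter group whose diagram is a path with labels $k,3,\dots,3$.

This representation is faithful [Hu, §5.4]. By the classification of finite Coxeter groups [Hu, §§2.7, 6.4], the finite groups with such a diagram are $A_D$ for $k=3$, $B_D$ for $k=4$, $I_2(k)$ for $D=2$, and $H_3,H_4$ for $k=5$. ∎

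### Algebraicity in $x$

Assume one of cases 1–3. Then $Q\ne0$ and $2D-(D-1)Q\ne0$. We claim that all components of any tuple are algebraic functions of $x$.

The $\alpha_j$ have finite monodromy and moderate growth, so they are algebraic. The function $\sum_jU_j-QF$ is single-valued, hence rational. It follows that $DU_0-QF$ and $U_0+(2-Q)F$ are algebraic. This linear system has determinant $2D-(D-1)Q$, so $F$ and $U_0$ are algebraic.

Next, $(f_a-f_b)/\sqrt\sigma$ is rational, and $f_i-f_j=\varphi_i-\varphi_j$ is meromorphic on $\hat S$. Since $q,r\ne0$, each component is determined by these differences and by $F$ or $U_0$. This proves the claim.

### Algebraicity in $\tau$

Keep $\tau$ fixed. Let $\theta$ be any derivation of $\mathbb C$ that vanishes on $\Bbbk(\tau)$. It extends uniquely to algebraic functions of $x$, with $\theta x=0$. By uniqueness, it acts on Puiseux expansions by
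$$\theta\sum_jc_j(x-e)^{j/k}=\sum_j\theta(c_j)(x-e)^{j/k}-\theta(e)\,\partial_x\sum_jc_j(x-e)^{j/k},$$
and it acts coefficientwise on expansions at infinity.

The function $\theta f$ is a rational expression in $x$ and $f$. So it is single-valued and meromorphic wherever $f$ is. The displayed formula shows that $\theta$ preserves holomorphy in $x$, parity in $\zeta$, and decay at infinity.

Hence $\theta$ maps tuples to tuples. It acts coefficientwise on the data at infinity, and it satisfies the analogue of (14).

By Step 1 of §6, $\theta\eta_0$ is admissible. It has no principal parts, so $\theta\eta_0=0$ by Lemma 4. Its coefficient of $\zeta^{-1}$ at $\beta$ is $-\frac12\theta(e_\beta)(\eta_0)_{\beta,1}$. Hence $\theta(e_\beta)=0$.

It follows that $\theta\xi_{\beta,k}$ is admissible with no principal parts, so it vanishes too. Thus $\theta$ annihilates $\mathcal R$. By (3) and Lemma 6, it annihilates the functions $m(x)$ and $T_g(m(x))$.

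Now take a point $x_*$ of the annulus. Every derivation of $\mathbb C$ over $\Bbbk(\tau,x_*)$ annihilates the numbers $m(x_*)$ and $T_g(m(x_*))$. In characteristic zero, this means that both numbers are algebraic over $\Bbbk(\tau,x_*)$.

This holds for every $(\tau,x_*)$ in an open set, and there are only countably many polynomials over $\Bbbk$. By Baire's theorem and analyticity, the functions $m(x)$ and $T_g(m(x))$ of $(\tau,x)$ are algebraic over $\Bbbk(\tau,x)$.

Since $m$ depends nontrivially on $x$, the function $T_g$ is algebraic over $\Bbbk(\tau,m)$. Its Taylor coefficients in $m$ are then algebraic in $\tau$. By (18), so is $G_g$.

### The converse

Let $Q\notin\{0,\,2D/(D-1)\}$, and suppose that $T_0$ is algebraic. Fix a generic small $\tau$ and take $f=\eta_0$.

Then $U_0=Q\,(m(x)-x)/s$ is algebraic in $x$. So are its continuations $U_j$ and $U_0-Q\alpha_0$. Hence all the $\alpha_j$ are algebraic.

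The representation of $\mathcal G$ is irreducible. Indeed, suppose that some $\varrho_j$ moves a vector of an invariant subspace. Then that subspace contains the $j$-th basis vector, and hence all basis vectors because $Q\ne0$. Otherwise the subspace is fixed pointwise, and it is zero because the Cartan determinant is nonzero.

The linear relations among the functions $\alpha_j$ form an invariant subspace. It is proper, because $\alpha_0=rY\ne0$. So the $\alpha_j$ are linearly independent.

Therefore $\mathcal G$ is the monodromy group of a finite family of algebraic functions, and it is finite. By Lemma 7, one of cases 1–3 holds. ∎
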